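\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\p{\partial}
\def\cS{\mathcal{S}}
\def\cD{\mathcal{D}}
\def\cP{\mathcal{P}}
\def\cC{\mathcal{C}}
\def\lan{\langle}
\def\ran{\rangle}
\def\lsa{\lessapprox}
\def\lo{\mathrm{lo}}
\def\hi{\mathrm{hi}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[No scattering without radiation]{No scattering without radiation for energy critical wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth solutions of energy critical wave equations which converge, at a polynomial rate and in both time directions, to a sum of solitons without radiation. For wave maps from $\R^{1+2}$ to any closed manifold, and for critical semilinear systems in dimensions three and four, we prove that such a collision has no effect: the solitons leave with the velocities, shapes and trajectories with which they arrived. The number of solitons is arbitrary, and no symmetry or nondegeneracy is assumed. Product targets show that the conclusion is optimal.
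\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with soliton collisions for wave maps into a closed manifold $N\subset\R^m$,
\begin{equation}\label{WM}
\Box u\perp T_uN,\qquad u:\R^{1+d}\to N,\quad d=2,
\end{equation}
and for the semilinear systems
\begin{equation}\label{NLW}
\Box u=F(u),\qquad u:\R^{1+d}\to\R^m,\quad d=3,4,
\end{equation}
where $F$ is a homogeneous polynomial map of degree $n=\frac{d+2}{d-2}$. For \eqref{WM}, which is cubic in normal coordinates, we put $n=3$. We write $X=(t,x)$, $\p=\nabla_{t,x}$ and $\Box=\p_t^2-\Delta$. All solutions have finite energy and tend to a fixed point $u_\infty$ as $|x|\to\infty$, with $u_\infty=0$ for \eqref{NLW}.

The background of this work is the principle that \emph{colliding solitons must radiate}. Duyckaerts, Kenig and Merle established it for radial solutions in odd dimensions by means of exterior energy estimates, and deduced soliton resolution \cite{DKM13,DKM23}. C\^ote, Kenig and Schlag \cite{CKS} showed that the underlying linear estimate is false in even dimensions. That obstacle has since been overcome for radial and equivariant solutions, see \cite{DKMM,JL1,JL2}, and \cite{CDKM,CL} for the structure of nonradiative solutions outside a cone. In symmetry classes, however, all solitons are at rest. Without symmetry, the radiation produced by collisions was singled out as the main challenge in \cite{DJKM}. Chen, Holmer and Shen \cite{CHS} recently obtained, for the scalar equation in $d=3$, a resolution with fixed velocities and the rigidity of compact solutions. This leaves open what solitons of different velocities can do to each other without radiating. The closest result is due to Martel and Merle \cite{MM18}, who proved inelasticity for two ground states in $d=5$ under a non-cancellation condition, by computing the leading term of their interaction. We know of no published result of this kind in even dimensions.

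Here we determine the outcome of radiationless collisions for all of the equations \eqref{WM}, \eqref{NLW}. A \emph{stationary state} is a nonconstant time independent solution $Q$. It is smooth, and so is its Kelvin transform
\[
Q^*(y)=u_\infty+|y|^{2-d}\big(Q(y/|y|^2)-u_\infty\big),
\]
which solves the same elliptic equation on all of $\R^d$, see \cite{SU,BK}. We topologize stationary states by the $C^\infty_{\rm loc}$ convergence of $Q$ and $Q^*$. For $|v|<1$, let $(\tau_v,y_v)$ be the Lorentz coordinates in which the line $\Gamma_v=\{x=vt\}$ is at rest. Thus $Q\circ y_v$ is a soliton of velocity $v$. We write $A\lsa B$ if $A\le C_\eps\lan X\ran^\eps B$ for every $\eps>0$. For quantities depending on $t$ alone, or on a region $\lan X\ran\lesssim R$, the factor is $\lan t\ran^\eps$ or $R^\eps$.

\begin{defi}\label{def}
A global smooth solution $u$ of \eqref{WM} or \eqref{NLW} is an \emph{elastic collision} if $\|\p^\alpha u(t)\|_\infty\lsa1$ for all $\alpha$, and if there are $\gamma>\frac1{n-1}$ and finite sets of velocities $V_\pm$ such that
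\begin{equation}\label{multi}
\Big\|\p u(t)-\sum_{v\in V_\pm}\p(Q_{v,t}\circ y_v)(t)\Big\|_{L^2}\lesssim|t|^{-\gamma}\qquad\text{as }t\to\pm\infty .
\end{equation}
Here the subscript $t$ is not differentiated, and $Q_{v,t}(y)=\lambda^{-\frac{d-2}2}Q((y-a)/\lambda)$, where $Q,\lambda,a$ depend on $(v,t)$, $Q$ stays in a compact set of stationary states, and $\lambda+\lambda^{-1}+|a|\lsa1$.
\end{defi}

The definition allows for logarithmic drifts of the parameters. For $d=2,4$ the condition $\gamma>\frac12$ is the same as in the classification of multi-solitons in $d=5$ in~\cite{MM26}.

\begin{thm}\label{main}
Every elastic collision satisfies $V_+=V_-$. If, for some $v\in V_+$, there are stationary states $Q_v^\pm$ and $c>0$ with $\|Q_{v,t}-Q_v^\pm\|_\infty\lesssim|t|^{-c}$ as $t\to\pm\infty$, then
\[
Q_v^+=Q_v^-.
\]
\end{thm}

In other words, solitons cannot be deflected, merge or split unless radiation is present. The identity $Q_v^+=Q_v^-$ holds between functions, not merely modulo symmetries. It therefore excludes any change of shape or scale, as well as the shifts of trajectory which are familiar from integrable equations on the line.

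In this generality one cannot go on to conclude that there is only one soliton. If $N=N_1\times\dots\times N_J$, or if \eqref{NLW} decouples, then one soliton in each factor gives an elastic collision with $J$ arbitrary velocities. For $N=\mathbb S^2$ and for scalar equations one expects no elastic collision of several solitons at all. We do not prove this, nor do we remove the smoothness and the rate from Definition~\ref{def}.

Theorem~\ref{main} rests on a symmetry of the far field, which takes the place of an exterior energy estimate. Fix a finite set $V\ne\emptyset$ of velocities and put
\[
\Gamma=\bigcup_{v\in V}\Gamma_v,\qquad w(X)=1+\min_{v\in V}|x-vt|.
\]
Let $\cS^b$ be the space of smooth functions with $|\p^\alpha f|\lsa w^{-b-|\alpha|}$ for all $\alpha$, and let $\cS^\infty=\bigcap_b\cS^b$. These spaces are preserved by the \emph{antipodal dilation}
\[
(Tf)(X):=(-1)^df(-2X).
\]
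Let $\cP$ be the set of nonzero real polynomials all of whose roots belong to the multiplicative group $\Lambda=\{(-2)^j:j\in\Z\}$.

\begin{thm}\label{anti}
Let $d\ge2$. Let $F(U,\p U)$ be a finite sum of terms $c(U,\p U)M$, where $c$ is bounded together with all its derivatives, and $M$ is a monomial in $U,\p U$ with $j\ge2$ factors, $k$ of which are derivatives, such that $(j-1)\frac{d-2}2+k\ge2$. If $d$ is odd, assume that $F$ is odd. Suppose that
\[
U\in\cS^\kappa\ \text{ for some }\kappa>\tfrac{d-2}2,\qquad \Box U-F(U,\p U)\in\cS^\infty .
\]
Then for every $b$ there exists $p\in\cP$ such that $p(T)U\in\cS^b$.
\end{thm}

The operator $T$ exchanges future and past. A difference between the incoming and outgoing solitons would produce an eigenvalue in $-\Lambda$, and $\Lambda\cap(-\Lambda)=\emptyset$. Note that the equation plays no role near $\Gamma$, which is why no spectral information on the solitons is needed. Note also that, in contrast to \cite{CKS}, it is the \emph{even} dimensions which are favorable here, as they require no parity of $F$. Theorem~\ref{anti} is proved in Section~\ref{sec:anti}.

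In Section~\ref{sec:reg} we show that its hypothesis follows from localization of the energy.

\begin{prop}\label{reg}
Let $F$ be as in \eqref{NLW} if $d=3,4$. If $d=2$, let $F=A(U)(\p U,\p U)$ with $A\in C_c^\infty$ and $A(0)=0$. Assume that $U$ tends to $0$ at spatial infinity, that $|\p^\alpha U|\lsa1$ for all $\alpha$, that $\Box U-F\in\cS^\infty$, and that for some $\gamma>\frac1{n-1}$
\begin{equation}\label{loc}
\|\p U(t)\|_{L^2(w\ge r)}\lesssim_\eps(r+|t|)^\eps r^{-\gamma}\qquad\text{for all }t\in\R,\ r\ge1,\ \eps>0 .
\end{equation}
Then $U\in\cS^\kappa$ with $\kappa=\frac{d-2}2+\gamma$.
\end{prop}

The difficulty is that a wave emitted by one soliton and absorbed by another would never reach infinity, so that its absence has to be proved. The two results are combined in Section~\ref{sec:main}.

Theorem~\ref{main} is a classical counterpart of the theorem of Aks \cite{Aks} that scattering implies particle production. The same trivial scattering is exhibited by the explicit multi-solitons of Ward's integrable model \cite{Ward}. At leading order, Theorem~\ref{anti} is the antipodal matching behind the soft theorems of physics \cite{St}; the point here is that it survives the nonlinearity to all orders. Applying polynomials in the dilations is a standard device in the study of waves at infinity, cf.~\cite{BVW}, and the bootstrap in Section~\ref{sec:reg} is in the spirit of Agmon's proof of the decay of embedded eigenfunctions \cite{Ag}.

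\section{Antipodal symmetry of the far field}\label{sec:anti}

Let $D=-i\p$. We use a space-time Littlewood--Paley decomposition $P_\rho=\varphi(\rho D)$, indexed by the \emph{wavelength} $\rho\in2^\Z$, with $\varphi$ even and supported in $\frac12<|\xi|<2$. We put $P_{>\rho}=1-\sum_{\rho'\le\rho}P_{\rho'}$. The letter $N$ now denotes an arbitrarily large exponent.

\subsection{Two lemmas}

Let $E^\pm$ be the forward and backward fundamental solutions of $\Box$. For $m\in C_c^\infty(\R^{1+d}\setminus\{0\})$ set
\[
K^\pm=m(D)E^\pm,\qquad K_\rho^\pm=m(\rho D)E^\pm=\rho^{1-d}K^\pm(\cdot/\rho).
\]
The \emph{group velocity} of a null covector $(\xi_0,\xi')$ is the unit vector $\nu=-\xi'/\xi_0$.

\begin{lem}\label{ker}
One has
\begin{equation}\label{Kbd}
|\p^\alpha K^\pm(X)|\lesssim\lan X\ran^{-\frac{d-1}2}\lan|x|\mp t\ran^{-N}.
\end{equation}
Moreover, $K^\pm$ decays rapidly outside any conic neighborhood of the directions $\pm(1,\nu)$, where $\nu$ runs over the group velocities of the null covectors in $\supp m$.
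\end{lem}

\begin{proof}
The kernel $K^\pm$ is the convolution of a Schwartz function with a tempered distribution supported in $\pm t\ge|x|$. It therefore decays rapidly on $\pm t\le0$. The Fourier transform of $K^+-K^-$ is a smooth density on the null cone, supported in $\supp m$. For this difference both statements are the usual stationary phase bounds.
\end{proof}

Along a line parallel to $\Gamma_v$, the functions $|x|\mp t$ are monotone with slope at least $1-|v|$ in absolute value. Hence, uniformly in $X$,
\begin{equation}\label{line}
\int_\R\lan|x+vs|\mp(t+s)\ran^{-2}\,ds\lesssim1 .
\end{equation}

The second lemma describes how the radiation of multipoles on distinct lines can cancel. For a covector $k$, let $(\omega_v,\eta_v)$ be its components dual to $(\tau_v,y_v)$. On the null cone $\cC=\{k\neq0:\omega_v^2=|\eta_v|^2\}$ put $\theta_v=\eta_v/\omega_v\in\mathbb S^{d-1}$. On $\cC$, the sign of $\omega_v$ is independent of $v$. The letter $Y$ runs over a real orthonormal basis of the spherical harmonics of degree at most $L$. We identify $Y$ with a homogeneous harmonic polynomial, whose degree is denoted by $l$.

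\begin{lem}\label{sep}
Let $\beta\in\R\setminus\Z$ and $A_{vY}\in C^\infty(\R\setminus\{0\})$. Assume that
\begin{equation}\label{rel}
\sum_{v,Y}A_{vY}(\omega_v)Y(\theta_v)=O(|k|^\beta)\qquad\text{on }\cC\text{ as }k\to0,
\end{equation}
where each derivative along $\cC$ costs at most a factor $|k|^{-1}$. Then
\[
A_{vY}(\omega)=\sum_{l\le j<\beta}(c_{vYj}+c'_{vYj}\sgn\omega)\,\omega^j+O(|\omega|^\beta)\qquad\text{as }\omega\to0,
\]
with $j$ integer, and the polynomial $\sum_{v,Y,j}c_{vYj}\,\omega_v^{j-l}Y(\eta_v)$ vanishes on $\cC$.
\end{lem}

\begin{proof}
We work on the half of $\cC$ where $\omega_v>0$, and begin with the following claim.

\emph{Suppose that $\sigma\in\mathbb C$ and that the polynomials $\pi_{vY}$, not all zero, satisfy}
\begin{equation}\label{exact}
\sum_{v,Y}\omega_v^\sigma\,\pi_{vY}(-\log\omega_v)\,Y(\theta_v)=0 .
\end{equation}
\emph{Then $\sigma\in\Z$, all $\pi_{vY}$ are constant, and $\pi_{vY}=0$ whenever $l>\sigma$.}

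Let $J$ be the largest degree of the $\pi_{vY}$, and let $v$ be any velocity at which it is attained. Let $c_Y$ be the coefficient of degree $J$ in $\pi_{vY}$, and let $Y_*\neq0$ be the part of highest degree, say $l_*$, of $\sum c_YY$. In the rest frame of $v$ take
\[
k=e^{-s}(1,\theta),\qquad\theta=\tfrac12(\zeta\bar e+\zeta^{-1}e),\qquad|\zeta|=1,
\]
where $e=e_1+ie_2$ with $e_1,e_2$ orthonormal. A nonzero harmonic polynomial is not divisible by $\eta\cdot\eta$, so it does not vanish on all complex null vectors. Thus we can arrange that $Y_*(e)\ne0$. After a small rotation we also have $v'\cdot e\ne0$ for all other velocities $v'$, measured in this frame. Then $e^s\zeta\omega_{v'}$ is holomorphic and nonzero near $\zeta=0$, and $\theta_{v'}$ is holomorphic there.

Multiply \eqref{exact} by $e^{\sigma s}$ and continue it in $\zeta$ towards $0$, avoiding the zeros of the $\omega_{v'}$. The coefficient of $s^J$ gives
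\[
G(\zeta)+\zeta^{-\sigma}H(\zeta)=0,\qquad G=\sum_Yc_YY(\theta)=(2\zeta)^{-l_*}\big(Y_*(e)+O(\zeta)\big),
\]
where $G$ is a Laurent polynomial and $H$ is holomorphic at $0$. Consequently $H\neq0$, $\sigma\in\Z$ and $l_*\le\sigma$. If $J\ge1$, the coefficient of $s^{J-1}$ shows that $J\zeta^{-\sigma}H(\zeta)\log\zeta$ is meromorphic at $0$, which is absurd. The claim follows.

Now write $k=e^{-s}(1,\theta)$ in a fixed frame. For $i=(v,Y)$, let $\omega_v=e^{-s}q_i(\theta)$, $\phi_i(\theta)=Y(\theta_v)$ and $B_i(s)=A_{vY}(e^{-s})$. Then \eqref{rel} says that $\sum_i\phi_i(\theta)B_i(s-\log q_i(\theta))$ and all its derivatives are $O(e^{-\beta s})$. Differentiating in $\theta$ at a point $\theta_0$, we find for every $\alpha$
\[
\sum_i\Pi_{\alpha i}(-\p_s)B_i(s-\log q_i(\theta_0))=O(e^{-\beta s}),\qquad
\Pi_{\alpha i}(\sigma):=q_i^{-\sigma}\p_\theta^\alpha(\phi_iq_i^\sigma)\big|_{\theta_0}.
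\]
The $\Pi_{\alpha i}$ are polynomials. For $\sigma\notin\Z$ the analytic functions $\phi_iq_i^\sigma$ are linearly independent by the claim, so the columns of $(\Pi_{\alpha i}(\sigma))$ are independent. The ideal generated by the maximal minors of this matrix therefore has a generator $\Pi\neq0$ with integer roots only. By Cramer's rule, $\Pi(-\p_s)B_i=O(e^{-\beta s})$ for each $i$. Solving this differential equation gives
\[
B_i(s)=\sum_{j<\beta}e^{-js}\pi_{ij}(s)+O(e^{-\beta s}),
\]
a finite sum over integers $j$ with polynomials $\pi_{ij}$. Inserting it into \eqref{rel} shows that \eqref{exact} holds for each $\sigma=j$. By the claim, $A_{vY}=\sum_{l\le j<\beta}c^+_{vYj}\omega^j+O(\omega^\beta)$ for $\omega>0$. Furthermore, the homogeneous polynomials $\sum_{v,Y}c^+_{vYj}\omega_v^{j-l}Y(\eta_v)$ vanish on half of $\cC$, hence on $\cC$. The other half yields coefficients $c^-$ with the same properties, and we put $c=\frac12(c^++c^-)$, $c'=\frac12(c^+-c^-)$.
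\end{proof}

\subsection{The linear equation}

\begin{prop}\label{lin}
Let $z\in\cS^\kappa$ with $\kappa>0$, and let $\Box z\in\cS^{b+2}$. Then for every $b'<b$ there exists $p\in\cP$ with $p(T)z\in\cS^{b'}$.
\end{prop}

\begin{proof}
We may assume that $b>0$ and $b\notin\Z$. Let $\cD^a$ be the space of tempered distributions $f$ such that, for all $\eps$, $N$ and for $\rho$ bounded below,
\begin{equation}\label{Da}
|P_\rho f(X)|\lesssim(\rho+|X|)^\eps\rho^{-a}(1+w/\rho)^{-N}.
\end{equation}
It is preserved by $T$. A subscript $v$ on $\cS$ or $\cD$ refers to the single line $\Gamma_v$. Since the kernel of $P_\rho$ has vanishing moments, $\cS^0\subset\cD^0$. By a \emph{line distribution} we mean a finite sum of terms $M(\tau_v)\p^\alpha\delta(y_v)$ in which $M$ and all its derivatives are $\lsa1$. These belong to $\cD_v^0$.

\smallskip
\emph{Step 1: multipoles.} Choose a smooth partition of unity $1=\sum\chi_v$, homogeneous of degree $0$ for $|X|\ge1$, where $\chi_v$ vanishes in a conic neighborhood of the other lines for $|X|\ge1$. Then
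\[
\Box(\chi_vz)=f_v+g_v,\qquad f_v=\chi_v\Box z\in\cS_v^{b+2},\qquad g_v=[\Box,\chi_v]z,\qquad\sum_vg_v=0 .
\]
On the support of $g_v$ we have $w\simeq\lan X\ran$. Hence $|\p^\alpha g_v|\lesssim\lan X\ran^{-|\alpha|}$, and $\hat g_v$ is smooth away from $0$, with $|\p^\alpha\hat g_v(\xi)|\lesssim|\xi|^{-d-1-|\alpha|}$.

Fix $v$ and drop it from the coordinates. Let $L$ be the largest integer below $b+2-d$, or $L=-1$ if $b+2<d$. The moments $M_\alpha(\tau)=\int f_v(\tau,y)y^\alpha\,dy$ converge for $|\alpha|\le L$, and we claim that
\[
e_v:=f_v-\sum_{|\alpha|\le L}\frac{(-1)^{|\alpha|}}{\alpha!}M_\alpha(\tau)\p^\alpha\delta(y)\in\cD_v^{b+2}.
\]
To see this, split $f_v$ smoothly at $|y|\simeq\rho$. The outer part satisfies \eqref{Da} by its derivative bounds and the vanishing moments of the kernel. Its moments are $O((\rho+|\tau|)^\eps\rho^{|\alpha|+d-b-2})$, so their contributions satisfy \eqref{Da} as well. For the inner part, expand the kernel in $y$ to order $L$ and use $\int_{|y|\lesssim\rho}\lan y\ran^{L+1-b-2}dy\lesssim\rho^{L+d-b-1}$.

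Every polynomial in $\eta$ is a combination of terms $|\eta|^{2j}Y(\eta)$, and $\Delta_y=\p_\tau^2-\Box$. We can therefore write
\begin{equation}\label{fv}
f_v=\mu_v+\Box h_v+e_v,\qquad\mu_v=\sum_YN_{vY}(\tau)\,Y(D_y)\delta(y),
\end{equation}
where $\mu_v$ and $h_v$ are line distributions.

\smallskip
\emph{Step 2: restriction to the null cone.} For $a\in C_c^\infty((\R\setminus\{0\})\times\mathbb S^{d-1})$ consider the free wave
\[
\psi(\tau,y)=\iint e^{-i\omega(\tau-\tau_0+\theta\cdot y)}a(\rho\omega,\theta)\,\rho\,d\omega\,d\theta .
\]
It has wavelength $\simeq\rho$ and satisfies $|\psi|\lesssim\|a\|_{C^2}\lan(\tau-\tau_0)/\rho\ran^{-2}\lan y/\rho\ran^2$, with similar bounds on its derivatives. After inserting a frequency projection, it can thus be paired with any $f\in\cD_v^0$, and $\lan\Box f,\psi\ran=0$. By \eqref{fv} we have $\mu_v+g_v=\Box(\chi_vz-h_v)-e_v$. With $\beta=b+1-d$ this gives
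\begin{multline}\label{star}
\Big|\iint\Big(\hat g_v(\omega,\omega\theta)+\sum_Y\omega^l\hat N_{vY}(\omega)Y(\theta)\Big)e^{i\omega\tau_0}a(\rho\omega,\theta)\,\rho\,d\omega\,d\theta\Big|\\
\lesssim(\rho+|\tau_0|)^\eps\rho^{-\beta}\|a\|_{C^2}
\end{multline}
for $a$ supported in a fixed compact set. Define
\[
A_{vY}(\omega)=-\int\hat g_v(\omega,\omega\theta)Y(\theta)\,d\theta,\qquad
r_v(\omega,\theta)=\hat g_v(\omega,\omega\theta)+\sum_YA_{vY}(\omega)Y(\theta).
\]
Apply \eqref{star} with $\tau_0=0$ and with $a$ orthogonal to all $Y$. It shows that $r_v(\omega/\rho,\theta)$ is $O(\rho^{\eps-\beta})$ in a negative Sobolev norm, locally in $\omega\ne0$. The same function is $O(\rho^{d+1})$ in every $C^j$ norm. By interpolation it is $O(\rho^{\eps-\beta})$ in every $C^j$ norm. Since $\sum\hat g_v=0$, the $A_{vY}$ satisfy \eqref{rel} with $\beta-\eps$ in place of $\beta$, for every $\eps>0$. Thus Lemma~\ref{sep} applies.

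\smallskip
\emph{Step 3: structure of the source.} With the coefficients from that lemma, define $N^\flat_{vY}$ by
\[
\hat N^\flat_{vY}(\omega)=\sum_{l\le j<\beta}(c_{vYj}+c'_{vYj}\sgn\omega)\,\omega^{j-l}.
\]
Let $\varphi_0$ generate a dyadic partition of unity on $\R\setminus\{0\}$, and take $a=\varphi_0(\omega)\omega^{-l}Y(\theta)$ in \eqref{star}. Together with the expansion of $A_{vY}$ this yields
\[
\big|\varphi_0(\rho D_\tau)(N_{vY}-N^\flat_{vY})(\tau)\big|\lesssim(\rho+|\tau|)^\eps\rho^{\,l+d-2-b}.
\]
The exponent $l+d-2-b$ is negative because $l\le L$. Hence the sum of these dyadic pieces converges to a tempered distribution $N'_{vY}$, and $N_{vY}-N^\flat_{vY}-N'_{vY}$ is a polynomial. Only pieces of wavelength $\gtrsim\rho$ contribute to $P_\rho(N'_{vY}Y(D_y)\delta)$, and the transverse variables supply a factor $\rho^{-d-l}\lan y/\rho\ran^{-N}$. Therefore $N'_{vY}Y(D_y)\delta\in\cD_v^{b+2}$.

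The terms with coefficients $c_{vYj}$, summed over all indices, have as their Fourier transform a polynomial which vanishes on $\cC$. It is divisible by the symbol of $\Box$, so these terms add up to $\Box h_0$ with $h_0$ supported at the origin. What remains of $\sum\mu_v$ is a finite linear combination $\mu$ of the distributions
\[
\tau_v^j\,Y(D_y)\delta(y_v)\qquad\text{and}\qquad\mathcal F^{-1}\big[\sgn(\omega_v)\,\omega_v^{j-l}Y(\eta_v)\big].
\]
Since $\widehat{Tf}(\xi)=(-1)^d2^{-d-1}\hat f(-\xi/2)$, these are eigenvectors of $T$, with eigenvalues $(-2)^{j-l-d}$ and $(-2)^{-j-d-1}$, respectively. Both lie in $\Lambda$. Choose $p\in\cP$ with $p(4T)\mu=0$ and put
\[
Z=p(T)\Big(z-h_0-\sum_vh_v\Big).
\]
Then $Z=p(T)z$ off $\Gamma$, and $Z\in\cD^0$. As $\Box T=4T\Box$, we also have $\Box Z\in\cD^{b+2}$.

\smallskip
\emph{Step 4: conclusion.} Take $m=1$ on $\supp\varphi$. Then $P_\rho Z=K_\rho^+*P_\rho\Box Z$. The integration by parts is legitimate because $P_\rho Z$ decays rapidly away from $\Gamma$, while $K_\rho^+$ decays rapidly in timelike directions. From \eqref{Kbd} and \eqref{line} we get
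\[
|P_\rho Z(X)|\lesssim(\rho+|X|)^\eps\rho^{-b}.
\]
Since $\kappa>0$, we have $P_{>\rho}Z\to0$ pointwise as $\rho\to\infty$. Given $X$ with $w\ge2$ and a small $\epsilon_0>0$, let $\rho_0\simeq w^{1-\epsilon_0}$. The symbol bounds on $Z$ near $X$ and the decay of the kernel give $|(1-P_{>\rho_0})Z(X)|\lsa w^{-N}$. Summing over $\rho>\rho_0$ we find $|p(T)z|\lsa w^{-(1-\epsilon_0)b}$. Interpolation with the bounds for $\cS^0$ on balls of radius $\simeq w$ shows that $p(T)z\in\cS^{b'}$.
\end{proof}

\subsection{The nonlinear equation}

\begin{proof}[Proof of Theorem~\ref{anti}]
Let $\delta=\kappa-\frac{d-2}2$. The assertion holds for $b=\kappa$ with $p=1$. We assume that $p(T)U\in\cS^b$ and prove it for $b+\delta/2$.

By Taylor's formula, $F(U,\p U)$ agrees modulo $\cS^{b+2+\delta}$ with a finite combination of monomials $M=\prod_{i=1}^j\p^{\alpha_i}U_{a_i}$, where $k=\sum|\alpha_i|$ satisfies $(j-1)\frac{d-2}2+k\ge2$. If $d$ is odd, only odd $j$ occur. Thus $d(j-1)$ is even in all cases, and
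\[
TM=(-2)^{-k}\prod_{i=1}^j\p^{\alpha_i}TU_{a_i}.
\]
Let $q$ be the characteristic polynomial of multiplication by $(-2)^{-k}z_1\cdots z_j$ on the finite dimensional algebra $\R[z_1,\dots,z_j]/(p(z_1),\dots,p(z_j))$. Since $\Lambda$ is a group, $q\in\cP$. By the Cayley--Hamilton theorem, $q((-2)^{-k}z_1\cdots z_j)$ lies in the ideal generated by the $p(z_i)$. Letting $z_i$ act as $T$ on the $i$-th factor, we see that $q(T)M$ is a sum of products $\prod\p^{\alpha_i}f_i$, where one $f_i$ lies in $\cS^b$ and the others lie in $\cS^\kappa$. Hence
\[
q(T)M\in\cS^{b+(j-1)\kappa+k}\subset\cS^{b+2+\delta}.
\]
Now let $q$ denote the product of these polynomials over all monomials. Then
\[
\Box\,q(T/4)U=q(T)\Box U\in\cS^{b+2+\delta},
\]
and it remains to apply Proposition~\ref{lin} to $z=q(T/4)U$.
\end{proof}

\section{Energy localization and regularity at infinity}\label{sec:reg}

The aim of this section is Proposition~\ref{reg}. We first record a local smoothing estimate and some elementary consequences of \eqref{loc}.

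\begin{lem}\label{LE}
Let $R\ge2$ and $\rho\le R$, and let $f$ be supported in $|X|\le R$. Then
\[
\big\|(\rho+w)^{-\frac12}\rho^{-1}K_\rho^\pm*f\big\|_{L^2(|X|\le R)}\lsa\|(\rho+w)^{\frac12}f\|_{L^2}.
\]
\end{lem}

\begin{proof}
If $\supp m$ does not meet the null cone, then $K^\pm$ is a Schwartz function and the estimate follows from Young's inequality. So we may assume that $\xi'\ne0$ on $\supp m$. Then
\[
\rho^{-1}K_\rho^+*f=\tilde m(\rho D)\int_{s<t}\sin((t-s)|D_x|)f(s)\,ds,\qquad\tilde m=m/|\xi'|,
\]
and similarly for $K^-$. The operator $\tilde m(\rho D)$ is bounded on $L^2$ with the weight $(\rho+w)^{-1/2}(R+|X|)^{-\eps}$. It thus suffices to prove the estimate for the integral, for all $R$, with $w$ in place of $\rho+w$. For free waves we have
\[
\iint_{|x-vt|\le r}|e^{\pm it|D_x|}\phi|^2\,dx\,dt\lesssim r\|\phi\|_2^2 .
\]
Indeed, in the variable $y=x-vt$ the phase is $\pm|\xi'|+v\cdot\xi'$. Split $\R^d$ into finitely many convex cones, on each of which some partial derivative $\p_j$ of the phase stays away from zero, and apply Plancherel's theorem at fixed $y_j$.

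Consequently $\phi\mapsto w^{-1/2}e^{\pm it|D_x|}\phi$ has norm $O(\sqrt{\log R})$ from $L^2$ to $L^2(|X|\le R)$. Composing with the adjoint bounds the integral over any rectangle in $(s,t)$. Now use the Rademacher--Menshov decomposition of $\{-R\le s<t\le R\}$ into $O(\log R)$ families of rectangles with disjoint sides, and triangles of unit size along the diagonal. On the triangles the bound is trivial since $w\ge1$.
\end{proof}

For $X=(t,x)$ let $B(X)\subset\R^d$ be the ball of center $x$ and radius $w(X)/4$.

\begin{lem}\label{apr}
Assume that $U$ tends to $0$ at spatial infinity, that $|\p^\alpha U|\lsa1$ for all $\alpha$, and that \eqref{loc} holds with $\gamma>0$. Then
\[
w^{-1}\|U(t)\|_{L^2(B(X))}+|U(X)|+|\p U(X)|\lsa w^{-\gamma}.
\]
\end{lem}

\begin{proof}
The bound on $\p U$ follows by interpolation on a ball of radius $\frac14$. Next, choose a unit vector $e$ which makes an angle $\gtrsim1$ with all the vectors $vt-x$. Then $w(t,x+se)\simeq w(X)+s$ for $s\ge0$. Poincar\'e's inequality on a chain of balls along this ray shows that the mean of $U(t)$ over $B(X)$ is $\lsa w^{1-d/2-\gamma}$, and gives the $L^2$ bound. Finally, the means over consecutive concentric dyadic balls with radii between $\frac14$ and $w/4$ differ by $\lsa w^{-\gamma}$, and there are $O(1+\log w)$ such balls.
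\end{proof}

\begin{proof}[Proof of Proposition~\ref{reg}]
Put $\delta=(n-1)\gamma-1>0$, $a=4d+2$, and
\[
u_\rho=|\p P_\rho U|+\rho^{-1}|P_\rho U|.
\]
For $0<\theta<\frac1{4a}$ and $s\in\R$, let $H(\theta,s)$ be the statement that
\[
\|w^{-\frac12}u_\rho\|_{L^2(R\le\lan X\ran\le2R,\ w\ge R^\theta\lan\rho\ran)}\lesssim R^{-s}\qquad\text{for all }R\ge1,\ \rho\le R^{1-a\theta}.
\]
By \eqref{loc}, $H(\theta,-1)$ holds, and the part of this norm where $w\gtrsim R$ is $\lsa R^{-\gamma}$. We call a quantity \emph{negligible} if it is $O(R^{-N})$ for all $N$. Since $u_\rho\lsa\rho^N$ for $\rho\le1$, the wavelengths $\rho\le R^{-\theta}$ make a negligible contribution, and only $O(\log R)$ wavelengths matter. We shall prove that
\begin{equation}\label{boot}
H(\theta,s)\Longrightarrow H(\theta',s+c_0\theta)\qquad\text{for all }\theta'>\theta,\qquad c_0=\tfrac12\min(\delta,1).
\end{equation}
Fix $\theta_1\in(\theta,\theta')$, a large $R$, a wavelength $R^{-\theta'}\lesssim\rho\lesssim R^{1-a\theta'}$, and any $r\simeq R^{\theta_1}\lan\rho\ran$. Note that $r\ll R$ and $R^{\theta_1}\lesssim r/\rho\lesssim R^{2\theta'}$. Let
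\[
W=(P_{\rho/2}+P_\rho+P_{2\rho})U,\qquad\zeta=\prod_v\big(1-\chi(|y_v|/r)\big),
\]
where $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then
\[
\Box(\zeta W)=f+g,\qquad f=\zeta\Box W,\qquad g=[\Box,\zeta]W .
\]
The source $g$ is supported in the tubes $r\le|y_v|\le2r$, and
\begin{equation}\label{gbd}
|g|\lesssim r^{-1}(u_{\rho/2}+u_\rho+u_{2\rho}),\qquad\text{whence}\qquad\|w^{\frac12}g\|_{L^2(\lan X\ran\simeq R)}\lesssim R^{-s}.
\end{equation}

\emph{Step 1: the nonlinear source.} Let $\Omega$ be either the region $\lan X\ran\simeq R'$, $w\gtrsim r$ with $R'=R$, or a region $\lan X\ran\simeq R'$, $w\gtrsim R'$ with $R'\ge R$. We claim that
\begin{equation}\label{fbd}
\|w^{\frac12}f\|_{L^2(\Omega)}\lsa(R')^{-s-\delta\theta},
\end{equation}
and that in the second case $s$ may be replaced by $\max(s,0)$.

Let $\rho_1\simeq\rho(R')^{(\theta_1-\theta)/2}$, $U^{\lo}=P_{>\rho_1}U$ and $U^{\hi}=U-U^{\lo}$. The derivatives of order $N$ of $F(U^{\lo},\p U^{\lo})$ are $\lsa\rho_1^{-N}$. The part of this function at wavelength $\simeq\rho$ is therefore negligible with respect to $R'$. The same holds on $\Omega$ for the term in $\cS^\infty$. On $\Omega$, the weight $w$ exceeds $\rho_1$ by a power of $R'$. Hence the tails of all convolution kernels are negligible, and $U^{\lo}$ inherits the bounds of \eqref{loc} and Lemma~\ref{apr}.

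If $d=2$, we have in addition $|\p U^{\lo}|\lsa\rho_1^{-1}w^{-\gamma}$. Since $A(0)=0$,
\begin{align*}
|F(U,\p U)-F(U^{\lo},\p U^{\lo})|&\lesssim|U|\,(|\p U|+|\p U^{\lo}|)\,|\p U^{\hi}|+|\p U^{\lo}|^2|U^{\hi}|\\
&\lsa w^{-1-\delta}\sum_{\rho'\le\rho_1}u_{\rho'}.
\end{align*}
If $d=3,4$, let $2^*=\frac{2d}{d-2}$. By Sobolev's inequality and Lemma~\ref{apr}, $U(t)$ and $U^{\lo}(t)$ are $\lsa w^{-\gamma}$ in $L^q(B)$ for $B=B(X)$ and all $2^*\le q\le\infty$. H\"older's inequality with $q=d(n-1)$ gives
\[
\|F(U)-F(U^{\lo})\|_{L^2(B)}\lsa w^{-(n-1)\gamma}\|U^{\hi}\|_{L^{2^*}(B)}\lesssim w^{-1-\delta}\Big\|\sum_{\rho'\le\rho_1}u_{\rho'}\Big\|_{L^2(B)}.
\]
In either case we sum over a covering of bounded overlap and integrate in time. On $\Omega$ we have $w\gg(R')^\theta\lan\rho_1\ran$, and also $\rho_1\ll(R')^{1-a\theta}$. So $H(\theta,s)$ applies to every $\rho'\le\rho_1$ and yields \eqref{fbd}. In the second case we may use \eqref{loc} instead.

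\smallskip
\emph{Step 2: representation formulas.} The function $u_\rho$ is bounded by a finite sum of terms $\rho^{-1}|m(\rho D)W|$. Where all $|y_v|\ge4r$, we may replace $W$ by $\zeta W$ at a negligible cost. For \emph{both} signs we have
\begin{equation}\label{rep}
m(\rho D)(\zeta W)=K_\rho^\pm*(f+g).
\end{equation}
Indeed, multiply $\zeta W$ by $\chi(|X|/R')$ and let $R'\to\infty$. Where $w\gtrsim R'$, the resulting commutator has norm $\lsa(R')^{-\gamma}$ in $L^2(w\,dX)$ by \eqref{loc}, so its contribution tends to zero by Lemma~\ref{LE}. Where $w\ll R'$, its contribution tends to zero by \eqref{Kbd}.

For a point $X$ with $\lan X\ran\simeq R$, call the sign $-$ \emph{admissible} if $t\ge0$, and the sign $+$ admissible if $t\le0$. Call both signs admissible if $w(X)\lesssim r$. For an admissible sign, $\big||x|\mp t\big|\gtrsim R$. By \eqref{Kbd}, sources at $|X'|\ll R$ then contribute negligibly to \eqref{rep}. So do sources with $|X'|\gg R$ and $w(X')\ll|X'|$. The rest of $f$ is covered by the regions of Step~1, with $R'$ dyadic. Let $\Sigma$ be a subset of $\{\lan X\ran\simeq R,\ \min_v|y_v|\ge4r\}$ on which the sign $\pm$ is admissible. By Lemma~\ref{LE} and \eqref{fbd},
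\begin{equation}\label{key}
\big\|w^{-\frac12}\rho^{-1}\big(m(\rho D)W-K_\rho^\pm*g_R\big)\big\|_{L^2(\Sigma)}\lsa R^{-s-\delta\theta},
\end{equation}
where $g_R$ is the restriction of $g$ to a region $\lan X'\ran\simeq R$.

\smallskip
\emph{Step 3: gain near the lines.} Fix $v$, a large constant $C_0$ and a unit vector $e$. Let $\Sigma$ be the set where $\lan X\ran\simeq R$, $C_0r\le|y_v|\le2C_0r$, and $y_v$ makes an angle at most $\frac1{10}$ with $e$. Split $m=m^++m^-$ so that, in the rest frame of $v$, the group velocities on $\supp m^\pm$ satisfy $\pm\nu\cdot e\le\frac12$. We apply \eqref{key} to $m^\pm$ with the sign $\pm$.

If $X\in\Sigma$ and $|y_v(X')|\le2r$, then $y_v(X-X')$ has length $\gtrsim r$ and makes an angle at most $\frac15$ with $e$. By the second part of Lemma~\ref{ker}, the tube around $\Gamma_v$ therefore makes a negligible contribution to $K_\rho^\pm*g_R$. The other tubes are at distance $\gtrsim R$ from $\Sigma$. By \eqref{Kbd} and \eqref{line}, the integral of $\rho^{-1}|K^\pm_\rho(X-X')|$ over $X'$ in one of them, or over $X\in\Sigma$, is $\lesssim\rho(\rho/R)^{1/2}(r/\rho)^d$. Schur's test and \eqref{gbd} now bound their contribution to the weighted norm by
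\[
(\rho/R)^{\frac12}(r/\rho)^dR^{-s}\lesssim R^{-s-\frac{a\theta'}2+2d\theta'}=R^{-s-\theta'}.
\]
Summing over finitely many $e$, we obtain
\[
\|w^{-\frac12}u_\rho\|_{L^2(\lan X\ran\simeq R,\ C_0r\le|y_v|\le2C_0r)}\lsa R^{-s-2c_0\theta}.
\]

\emph{Step 4: conclusion.} In Step~3, the quantities $R$, $\rho$ and $r$ were only prescribed up to constants. Using it with $r/C_0$ in place of $r$, and at the three wavelengths in \eqref{gbd}, we find $\|w^{1/2}g_R\|_{L^2}\lsa R^{-s-2c_0\theta}$. We now apply \eqref{key} and Lemma~\ref{LE} on the two halves $\pm t\le0$ of the region in $H(\theta',\cdot)$. This proves \eqref{boot}.

Iterating \eqref{boot} along a sequence which increases from $\theta/2$ to $\theta$ shows that $H(\theta,s)$ holds for all $\theta$ and $s$. Let $\lan X\ran=R$ and $w=w(X)\ge R^{2a\theta}$, and choose $\rho_0\simeq wR^{-2a\theta}$. For $\rho\le\rho_0$, the function $P_\rho U$ is negligible in $L^2$ on a space-time ball of radius $\simeq w$ around $X$. Since it is frequency localized, all its derivatives at $X$ are negligible as well. By Lemma~\ref{apr} and the Cauchy--Schwarz inequality,
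\[
|\p^\alpha U(X)|\le|\p^\alpha P_{>\rho_0}U(X)|+O(R^{-N})\lsa\rho_0^{-|\alpha|-\frac d2}w^{1-\gamma}\lesssim R^{C_\alpha\theta}w^{-\kappa-|\alpha|}.
\]
If $w\le R^{2a\theta}$, the last bound follows from $|\p^\alpha U|\lsa1$. Since $\theta$ is arbitrarily small, $U\in\cS^\kappa$.
\end{proof}

\section{Comparison of the incoming and outgoing solitons}\label{sec:main}

We shall use Aronszajn's theorem \cite{Ar}: a smooth vector-valued function on $\R^d$ which locally satisfies $|\Delta f|\le C(|f|+|\nabla f|)$, and which vanishes to infinite order at a point, is zero. It applies to the difference of two smooth time independent solutions of \eqref{WM} or \eqref{NLW}.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $V=V_+\cup V_-$, which we may assume to be nonempty. Decreasing $\gamma$, we assume that $\gamma\le1$ if $d=2,4$ and $\gamma\le\frac12$ if $d=3$. The smoothness of the Kelvin transforms and the compactness in Definition~\ref{def} give
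\begin{equation}\label{Qup}
|Q_{v,t}(y)-u_\infty|+\lan y\ran|\nabla Q_{v,t}(y)|\lesssim_\eps|t|^\eps\lan y\ran^{-\max(1,d-2)}.
\end{equation}
By Aronszajn's theorem, each $Q^*-u_\infty$ has a nonzero Taylor coefficient at $0$. By compactness, its Taylor polynomial of some fixed order is bounded away from zero. Hence there is an integer $n_0$ such that, for every $\eta>0$ and all large $|t|$,
\begin{equation}\label{Qlow}
\sup_{|y|\ge|t|^\eta}|Q_{v,t}(y)-u_\infty|\ge|t|^{-\eta n_0}.
\end{equation}

\emph{Step 1: reduction to Theorem~\ref{anti}.} We first check \eqref{loc} for $u$. For $|t|\ge r/10$ it follows from \eqref{multi} and \eqref{Qup}. Let $r$ be large and $|t|\le t_1:=r/10$. The set $\{w\ge r\}$ at time $t$ is determined by the data on $\{|x|\ge3t_1\}$ at time $t_1$, and $\|\p u(t_1)\|_{L^2(|x|\ge2t_1)}\lesssim r^{\eps-\gamma}$. For \eqref{WM} we conclude by the energy inequality. For \eqref{NLW} we cut off the data by means of Hardy's inequality outside a ball. We then use finite speed of propagation and the small data theory, by which small data in $\dot H^1\times L^2$ give a global solution of comparable norm (see \cite{KM}; the contraction argument is the same for systems).

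By Lemma~\ref{apr}, $|u-u_\infty|\lsa w^{-\gamma}$. For \eqref{NLW} let $\Phi$ be the identity. For \eqref{WM} let $\Phi$ be a smooth map on the target which gives normal coordinates centered at $u_\infty$ near that point. Put $U=\Phi(u)$. In these coordinates the wave map equation has the form required in Proposition~\ref{reg}, because the Christoffel symbols vanish at the origin. It can fail only where $u$ is far from $u_\infty$, and there $w\lsa1$. The error thus lies in $\cS^\infty$. By Proposition~\ref{reg} and Theorem~\ref{anti}, for every $b$ there is $p\in\cP$ with
\begin{equation}\label{pU}
|p(T)U|\lsa w^{-b}.
\end{equation}
Since $\Lambda\cap(-\Lambda)=\emptyset$, for every $p\in\cP$ there are polynomials $q_1,q_2$ such that
\begin{equation}\label{bez}
1=q_1(T)\,p(T)+q_2(T)\,p(-T).
\end{equation}

Next, the function $u-u_\infty-\sum_{V_\pm}(Q_{v,t}\circ y_v-u_\infty)$ is $\lsa|t|^{-\gamma}$ on $2|t|\le|x|\le3|t|$, and its spatial gradient is $O(|t|^{-\gamma})$ in $L^2$. Comparing means over dyadic balls as in Lemma~\ref{apr}, we see that it is $\lsa|t|^{-\gamma}$ on $|x|\le|t|$. Fix $v$ and write $(\tau,y)$ for $(\tau_v,y_v)$. As $\gamma>\frac14$, we obtain
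\begin{equation}\label{tube}
u=Q_{v,t}(y)+O(|t|^{-\frac15})\qquad\text{for }|y|\le|t|^{\frac12},\quad t\to\pm\infty,
\end{equation}
where $Q_{v,t}=u_\infty$ if $v\notin V_\pm$. Finally, with $\sigma=\sgn\tau$ we have $T(\sigma f)=-\sigma Tf$, and hence
\begin{equation}\label{flip}
p(T)(\sigma f)=\sigma\,p(-T)f .
\end{equation}

\emph{Step 2: the velocities.} Suppose that $v\in V_+\setminus V_-$. Then $\sigma U=U+O(|t|^{-1/5})$ in the region of \eqref{tube}. If $|y|\le|t|^{1/3}$ and $|t|$ is large, all the dilates of $X$ which occur in \eqref{bez} lie in that region. By \eqref{pU}, \eqref{flip} and \eqref{bez},
\[
|U|\lsa\lan y\ran^{-b}+|t|^{-\frac15}\qquad\text{for }|y|\le|t|^{\frac13}.
\]
Take $b=n_0+1$ and $\eta=\frac1{5b}$. For $t^\eta\le|y|\le t^{1/3}$ we have $|U|\simeq|u-u_\infty|$, and \eqref{tube} gives $|Q_{v,t}(y)-u_\infty|\lesssim t^{\eps-1/5}$ as $t\to+\infty$. For larger $|y|$ the same bound follows from \eqref{Qup}. Since $\eta n_0<\frac15$, this contradicts \eqref{Qlow}. Thus $V_+\subset V_-$, and equality follows by time reversal.

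\smallskip
\emph{Step 3: the profiles.} Let $Q_v^\pm$ be as in the theorem, with $c\le\frac15$, and let $b\ge1$. The functions $Z^\pm=\Phi(Q_v^\pm(y))$ themselves satisfy the hypotheses of Theorem~\ref{anti}, with the single line $\Gamma_v$. After multiplying $p$ by further elements of $\cP$, we therefore have, besides \eqref{pU},
\[
|p(T)Z^\pm|\lesssim\lan y\ran^{\eps-b}.
\]
Let $Z=Z^+-Z^-$. In the region of \eqref{tube},
\[
U=\tfrac12(Z^++Z^-)+\tfrac12\sigma Z+O(|\tau|^{-c}).
\]
Applying $p(T)$ and using \eqref{flip}, we get $|p(-T)Z|\lsa\lan y\ran^{-b}+|\tau|^{-c}$ for $|y|\le|\tau|^{1/3}$. The left-hand side does not depend on $\tau$, so we may choose $\tau=|y|^{b/c}$. Thus both $p(T)Z$ and $p(-T)Z$ are $O(|y|^{\eps-b})$. By \eqref{bez}, so is $Z$.

As $b$ is arbitrary and $\Phi$ is a diffeomorphism near $u_\infty$, the difference $Q_v^+-Q_v^-$ decays faster than any power of $|y|$. The Kelvin transforms of $Q_v^+$ and $Q_v^-$ then agree to infinite order at the origin. By Aronszajn's theorem they coincide.
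\end{proof}

\end{document}
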